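\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{oq}{Open Question}

\newcommand{\eps}{\epsilon}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\gain}{\operatorname{gain}}
\newcommand{\loss}{\operatorname{loss}}
\newcommand{\Oh}{\widehat{O}}
\newcommand{\Eval}{\textsc{Eval}}

\title{Does Preprocessing Help in Repairing Parentheses?\\
\large Dyck Edit Distance within $1+o(1)$ in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Dyck edit distance, the number of edits needed to balance a string of parentheses of several types. We cut the string into windows, preprocess each window once, and reuse the result every time that window is compared with another. We obtain the following.
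\begin{description}
\item[Preprocessing] A window can be replaced by an \emph{outline}: a metric on a line, with polylogarithmic distortion, that supports a near-optimal repair whatever surrounds the window.
\item[Comparison] Two outlines can be aligned within a factor $1+o(1)$ in almost-linear time.
\item[Dyck edit distance] Consequently, a randomized algorithm approximates Dyck edit distance within a factor $1+o(1)$ in total time $n^{1+o(1)}$.
\end{description}
Previously, almost-linear time gave a factor $O(\log n)$, a constant factor took $\tilde O(n^{1.971})$ time, and a factor $1+\eps$ took quadratic time.
\end{abstract}

\section{Introduction}

The \emph{Dyck edit distance} $D(X)$ of a string $X$ of typed parentheses is the least number of insertions, deletions and substitutions that make $X$ balanced. It models the repair of nested documents and programs, generalizes string edit distance, and is closely related to RNA folding. It can be computed in cubic time~\cite{AP72}, and in $\tilde O(n^{(3+\omega)/2})$ time with fast matrix multiplication~\cite{BGSV16,CDXZ22}. An exact algorithm in near-linear time would give a breakthrough for clique detection~\cite{ABV15}.

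For long inputs one therefore settles for approximation. String edit distance now has constant-factor approximations in subquadratic time~\cite{CDGKS18,GRS20} and in time $n^{1+\delta}$~\cite{AN20}, and, very recently, approximation schemes~\cite{MR26,OAI26}. Dyck edit distance has lagged behind. The known reductions to strings~\cite{Sah14,KS23} decide from the heights alone which parts of $X$ to compare. An error deep inside $X$ distorts these decisions on logarithmically many levels, so the reductions lose a logarithmic factor even with an exact string algorithm.

Our starting point is an idea of Goldenberg, Rubinstein and Saha~\cite{GRS20}. They preprocess each string separately, so that the work can be shared among many comparisons. They also show that this helps on a single instance, whose windows take part in many comparisons.

{\bf We use the separate preprocessing of windows to obtain an almost-linear time approximation scheme for Dyck edit distance.} To keep errors from accumulating, we want a recursion of small depth $r$, and hence with $B=n^{1/r}$ windows per level. Finding how the windows fit together takes $B^{O(1)}$ comparisons. If each comparison made its own recursive calls, the overhead would be $B^{O(r)}$, a polynomial in $n$. In our algorithm only the preprocessing is recursive, and it is done once per window. The factor $B^{O(1)}$ then does not compound.

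\subsection*{Contributions}

\begin{theorem}[Dyck edit distance]\label{thm:main}
There is a randomized algorithm that, given a string $X$ of $n$ parentheses of any number of types, runs in time $n^{1+O(\log\log\log n/\log\log n)}$ and with probability at least $1-1/n$ outputs a number between $D(X)$ and $\big(1+(\log n)^{-\Omega(1)}\big)D(X)$.
\end{theorem}

The algorithm runs on a word RAM and estimates the value of the distance. The guarantee is asymptotic, and the constants are far from practical. The proof has three ingredients.

\begin{description}
\item[Exposed cuts] We identify the positions at which a window needs to interact with the rest of the string. They can be found from the window alone (Section~\ref{sec:exposed}).
\item[Preprocessing a window] On these positions, the Dyck edit distance of substrings is a line metric up to polylogarithmic distortion. This gives an accurate oracle for it at little cost (Section~\ref{sec:pre}).
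\item[Comparing two windows] What remains is an alignment problem in which skipping a substring costs its Dyck edit distance. We give an almost-linear time approximation scheme for it (Section~\ref{sec:query}).
\end{description}

\subsection*{More context on our results}

\begin{table}[ht]
\centering
\caption{Algorithms approximating Dyck edit distance; $k=D(X)$.}
\smallskip
\begin{tabular}{|l|l|l|}
\hline
Source & Time & Factor\\ \hline
\cite{Sah14} with \cite{AKO10} & $n^{1+\delta}$ & $(\log n)^{O(1/\delta)}$\\ \hline
\cite{Sah14,KS23} with \cite{OAI26} & $n^{1+o(1)}$ & $O(\log n)$\\ \hline
\cite{DKS22} & $\tilde O(n^{1.971})$ & $O(1)$\\ \hline
\cite{DKS22} & $\tilde O_\eps(nk)$ & $3+\eps$\\ \hline
\cite{DKS22} & $\tilde O_\eps(n^2)$ & $1+\eps$\\ \hline
{\bf This paper} & {\boldmath $n^{1+o(1)}$} & {\boldmath $1+o(1)$}\\ \hline
\end{tabular}
\end{table}

\paragraph{Dyck edit distance}
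The closest results are those of Das, Kociumaka and Saha~\cite{DKS22}, who also assemble a solution from distances between pairs of windows. To our knowledge, no constant factor was known in almost-linear time, and no approximation scheme in truly subquadratic time. For small distances there are fast exact algorithms~\cite{BO16,FGK22}, most recently in time $O(n)+\tilde O(k^3)$~\cite{dG26}.

\paragraph{Approximation schemes for strings}
We cannot use the scheme of OpenAI~\cite{OAI26} as a black box, since our cost of skipping a substring is not a sum over its symbols. Section~\ref{sec:query} does follow its plan: start from coarse estimates, improve them in passes, predict the alignment from earlier cost estimates, correct the prediction by online learning, and count separately the recursive calls that return to an earlier round. That plan builds on the observation of Mao and Rubinstein~\cite{MR26} that an alignment is nearly straight at most scales.

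The geometry needed for our skipping costs is new. We also replace the regularized optimization of~\cite{OAI26} by Clarkson's reweighting~\cite{Cla95}, and evaluate the tables by randomized multilevel Monte Carlo~\cite{Gil08,RG15}. The only approximation algorithm that we use without proof is that of Andoni, Krauthgamer and Onak~\cite{AKO10}.

\subsection{Open problems}

\paragraph{Folding distance}
In RNA folding, two complementary symbols can pair in either order. There is then no height function, on which our preprocessing depends.
\begin{oq}
Can the minimum number of unpaired symbols be approximated within a constant factor in almost-linear time?
\end{oq}

\paragraph{Sublinear queries}
Our comparison of two outlines reads both of them.
\begin{oq}
After preprocessing $X$ and $Y$ separately, can $k=D(XY)$ be approximated within $1+\eps$ in time $(k+1)n^{o(1)}$?
\end{oq}

\section{Exposed Cuts}\label{sec:exposed}

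In this section we show that a window needs to interact with the rest of the string only at a few well-behaved positions (Theorem~\ref{thm:exposed}).

\paragraph{Parameters and notation}
Throughout, $n$ is the length of the original input, which we assume to be large. Put
\[
\ell=\lceil\log_2 n\rceil,\qquad M=\lfloor \ell^{1/100}\rfloor,\qquad \eps=1/M,\qquad A=\ell^2 .
\]
The notation $\Oh(\cdot)$ hides a factor $2^{O(\ell\log\log\ell/\log\ell)}$, and ``w.h.p.'' means with probability $1-n^{-\omega(1)}$.

The \emph{cuts} $0,\dots,|X|$ lie between the symbols of $X$ and at its ends, and $X[x,y)$ is the substring between cuts $x$ and $y$. The \emph{height} $h(x)$ is the number of opening symbols before $x$ minus the number of closing ones.

A \emph{matching} is a non-crossing set of disjoint pairs of symbols, called \emph{arcs}. No arc may have a closing left end and an opening right end. An arc \emph{covers} the cuts between its ends. It is \emph{regular} if it joins an opening and a closing symbol of the same type. Regular arcs cost $0$; all other arcs and all unmatched symbols cost $1$. It is standard that $D(X)$ is the minimum cost of a matching (see~\cite{DKS22}). A symbol is \emph{irregular} if it is not on a regular arc. A matching of cost $c$ has at most $2c$ irregular symbols.

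\begin{claim}[Folklore]\label{cl:basic}
\emph{(a)} $|D(Y_1Y_2Y_3)-D(Y_1Y_3)|\le D(Y_2)$.
\emph{(b)} Every string $Y$ has a matching with at most two unmatched symbols. Hence $D(Y)\le |Y|/2+1$.
\end{claim}
\begin{proof}
(a) It suffices to show that removing two adjacent symbols that form a balanced pair preserves $D$. It clearly does not decrease $D$. Conversely, take a matching and remove the two symbols. At most two partners become unmatched. The removed cost pays for them, except when two partners are freed and the removed cost is $1$. In that case the partners lie on the same side and have the same direction, and we join them by an arc.

(b) Among any three consecutive symbols, two adjacent ones may form an arc. Remove them and repeat.
\end{proof}

We cancel adjacent balanced pairs with a stack, once, in linear time. From now on \emph{every nonempty substring has $D\ge1$}. By Claim~\ref{cl:basic}(a), $D(X[x,y))$ is then a metric on the cuts. It is at least $|h(x)-h(y)|/2$.

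\paragraph{Hills}
A \emph{hill} is a nonempty interval $Z=[x_1,x_2)$ such that $h(x_1)=h(x_2)<h(x)$ for all $x_1<x<x_2$. Such a cut $x$ lies \emph{inside $Z$ at depth} $h(x)-h(x_1)$. Any two hills are nested or disjoint.

\begin{claim}\label{cl:hill}
Take a matching of cost $c$ on a string that contains a hill $Z$. Let $i_Z$ count the irregular symbols of $Z$, and let $r_Z$ count the regular arcs with exactly one end in $Z$.
\begin{enumerate}
\item[(a)] $r_Z\le i_Z$, and $D(Z)\le3c$.
\item[(b)] Let $x$ lie inside $Z$ at depth $s$. Suppose that $x$ is covered by no arc with both ends in $Z$, and by $q$ of the $r_Z$ arcs. Then $i_Z-r_Z\ge s-q$.
\end{enumerate}
\end{claim}
\begin{proof}
(a) Suppose that $r_L$ of the arcs leave $Z$ to the left and $r_R$ to the right. Consider the prefix of $Z$ that ends with the last end of the $r_L$ arcs. Its regular opening symbols are matched within it, and its height gain is nonnegative. So $Z$ has at least $r_L$ irregular opening symbols. Symmetrically, it has at least $r_R$ irregular closing symbols. Restricting the matching to $Z$ gives $D(Z)\le c+r_Z\le 3c$.

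(b) The $q$ arcs do not cross, so they all leave on one side, say the right. The part of $Z$ after $x$ loses height $s$, and its regular closing symbols are matched within it. It therefore has at least $s+r_R-q$ irregular closing symbols. Add the $r_L$ irregular opening symbols from (a).
\end{proof}

A \emph{window} is a substring $C$ of $X$. Suppose that every hill $Z\subseteq C$ has an estimate
\begin{equation}\label{eq:hill}
D(Z)\le\tilde D(Z)\le36D(Z).
\end{equation}
A cut of $C$ is \emph{exposed} if it does not lie inside any hill $Z\subseteq C$ at depth more than $2\tilde D(Z)/\eps$. The two ends of $C$ are exposed. The substrings between consecutive exposed cuts are called \emph{segments}.

When a string is partitioned into windows, an arc is \emph{long} if its ends are in different windows, and \emph{short} otherwise. A cut is \emph{visible} if no short arc covers it.

\begin{theorem}[Exposed cuts]\label{thm:exposed}
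Let $X$ be partitioned into windows.
\begin{enumerate}
\item[(a)] There is a matching of cost at most $(1+2\eps)D(X)$ in which every visible cut is exposed.
\item[(b)] If $x_1\le x\le x_2$ are cuts of one window and $x$ is exposed, then $D(X[x_1,x))=O(M)\cdot D(X[x_1,x_2))$.
\item[(c)] If $Y$ is a concatenation of consecutive segments $Y_i$ of one window, then $\sum_iD(Y_i)\le \frac A2D(Y)$.
\end{enumerate}
\end{theorem}
\begin{proof}
(a) Charge a penalty $\eps$ to each regular long arc that has an end in a hill contained in a window. Apply Claim~\ref{cl:hill}(a) to the maximal such hills: a matching of cost $c$ has penalty at most $2\eps c$. So a matching that minimizes cost plus penalty has cost at most $(1+2\eps)D(X)$. Fix such a matching.

Let $x$ be a visible cut at depth $s$ inside a hill $Z$ of its window, and define $q$ as in Claim~\ref{cl:hill}(b). The $q$ arcs are long, and so they are penalized. Remove all arcs that touch $Z$, and match $Z$ optimally by itself. This frees $r_Z$ regular symbols and some number $i$ of irregular symbols outside $Z$. The old objective included at least $(i_Z+i)/2+\eps q$ for $Z$ and the freed symbols.

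Each remaining arc encloses all of the freed symbols or none. We can therefore match them among themselves by Claim~\ref{cl:basic}(b). Each new arc has cost plus penalty at most $1$, so we pay at most $D(Z)+(r_Z+i)/2+1$ in total. By minimality and Claim~\ref{cl:hill},
\[
2D(Z)\ \ge\ D(Z)+1\ \ge\ \tfrac12(i_Z-r_Z)+\eps q\ \ge\ \tfrac12\max(0,s-q)+\eps q\ \ge\ \eps s .
\]
Thus $x$ is exposed.

(b) We prove the following statement, from which (b) follows by restricting the matching.
\begin{quote}
$(*)$ In any matching of $X[x_1,x_2)$ of cost $c$, at most $219Mc$ arcs cover $x$.
\end{quote}
Put $s=\min(h(x)-h(x_1),h(x)-h(x_2))$. At most $s+2c$ regular arcs and $c$ other arcs cover $x$. If $s\ge1$, then $x$ lies at depth $s$ inside a hill $Z\subseteq[x_1,x_2)$. Hence $s\le72M\cdot D(Z)\le216Mc$.

(c) Take an optimal matching of $Y$, of cost $c$. Call an arc \emph{bad} if it covers an exposed cut. Removing the bad arcs leaves matchings of the segments, at an extra cost of at most $2$ per arc.

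Put a bad arc in class $j$ if the matching has cost in $[2^j,2^{j+1})$ on the substring that the arc spans, ends included. This cost is at least $1$, so there are at most $\ell+1$ classes. Class $j$ has at most $c/2^j$ outermost arcs. The arcs of class $j$ under one of them form a chain, because two disjoint ones would together span cost at least $2^{j+1}$. All arcs of the chain cover a common exposed cut, so by $(*)$ it has at most $219M\cdot2^{j+1}$ arcs. There are therefore $O(M\ell c)=o(Ac)$ bad arcs.
\end{proof}

\section{Preprocessing a Single Window}\label{sec:pre}

In this section we define the outline of a window and show how to compute it.

Give each segment $Y$ an integer length between $D(Y)$ and $\min(|Y|,2D(Y))$. Lay the segments end to end on the integers $0,\dots,N$, where $N\le|C|$. The integers that represent exposed cuts are \emph{real}. Join consecutive integers by edges of weight $1$. Join every two real integers by an edge whose weight is the Dyck edit distance of the substring between them. Let $d$ be the shortest-path metric of this graph. Let $\eta$ equal $h/2$ at real integers and interpolate linearly between them. The \emph{outline} consists of $d$, $\eta$, and the symbols of the one-symbol segments.

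\begin{lemma}\label{lem:outline}
The metric $d$ agrees with Dyck edit distance on real integers. For all $s_1\le s\le s_2$,
\[
\frac{s_2-s_1}{A}\le d(s_1,s_2)\le s_2-s_1,\qquad
|\eta(s_1)-\eta(s_2)|\le d(s_1,s_2),\qquad
d(s_1,s)=O(M)\cdot d(s_1,s_2).
\]
\end{lemma}
\begin{proof}
The first assertion follows from the triangle inequality, and $d(s_1,s_2)\le s_2-s_1$ is immediate. The lower bound on $d$ and the bound on $\eta$ hold on every edge, the former by Theorem~\ref{thm:exposed}(c).

For the last bound, a shortest path from $s_1$ to $s_2$ either visits $s$ or passes over it on an edge of some weight $w$. In the second case, both ends of the segment that contains $s$ are within $O(Mw)$ of that edge's ends, by Theorem~\ref{thm:exposed}(b). So the segment also has length $O(Mw)$.
\end{proof}

\begin{theorem}[Preprocessing]\label{thm:pre}
Suppose that a subroutine returns estimates $\hat D(Y)\in[D(Y),\alpha D(Y)]$ for substrings $Y$ of $C$, where $\alpha\le2$. Using calls of total length $|C|\ell^{O(1)}$ and $|C|\ell^{O(1)}$ further time, we can construct an outline of $C$ and an oracle $\hat d$ with $d\le\hat d\le(1+O(\eps))\alpha d$. The oracle answers in time $\ell^{O(1)}$.
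\end{theorem}
\begin{proof}
\emph{Estimating the hills.} Decompose the forest of hills into heavy paths, always continuing to the longest child. Each symbol lies in the top hills of $O(\ell)$ paths. Consider a path $Z_1\supset\dots\supset Z_m$, with sentinel estimates $\infty$ at index $0$ and $0$ at index $m+1$. For each power of two $\theta\le12n$, binary search finds an index $i$ with $\hat D(Z_i)>\theta\ge\hat D(Z_{i+1})$. The calls have total length $O(|C|\ell^3)$.

Let $\tilde D(Z)$ be three times the least estimate computed for a hill that contains $Z$ and is on the same path. Claim~\ref{cl:hill}(a) gives $\tilde D(Z)\ge D(Z)$. It also shows that every hill contained in $Z$ has estimate at most $6D(Z)$. So the search with $6D(Z)\le\theta<12D(Z)$ ends with $Z_{i+1}\supseteq Z$, which proves~\eqref{eq:hill}.

\emph{The outline.} One traversal of the forest now finds the exposed cuts. Give a segment $Y$ the length $\min(|Y|,\lfloor\hat D(Y)\rfloor)$.

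\emph{The oracle.} Consider two real integers that are $R$ apart. Let $g$ be the largest power of two with $g\le\max(1,\eps R/A)$. Move each of the two to the first real integer of its cell $[ig,(i+1)g)$. Each moves by at most $g-1\le\eps R/A$, which is at most $\eps$ times their distance in $d$. Return the estimate for the moved pair plus the two displacements.

The moved integers are $O(gA/\eps)$ apart. We compute the estimates for all such pairs in advance. For each $g$, a symbol belongs to $O(A^2/\eps^2)$ of these substrings. Finally, a shortest path between two arbitrary integers either stays in one segment or passes through a real neighbor of each. So a general query reduces to at most four real ones.
\end{proof}

\section{Comparing Two Preprocessed Windows}\label{sec:query}

In this section we compare a substring $X[x,x')$ of one window with a substring $X[y',y)$ of a later window. All four cuts are exposed. Number the first outline $0,\dots,N_1$ from $x$ to $x'$. Number the second $0,\dots,N_2$ from $y$ \emph{leftwards} to $y'$. Write $d_1,\eta_1$ and $d_2,\eta_2$ for the two outlines.

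A \emph{point} is a pair $z=(s_1,s_2)$, and points are ordered coordinatewise. The \emph{time} of $z$ is $\tau(z)=s_1+s_2$, and its \emph{offset} is $s_1-s_2$. Put $\Delta(z)=\eta_1(s_1)-\eta_2(s_2)$. Let $d=d_1+d_2$ be the sum metric on points. We have an oracle with $d\le\hat d\le a_0d$, where $1\le a_0\le3$.

A \emph{walk} has two kinds of steps.
\begin{itemize}
\item A \emph{jump} goes from any point $z$ to any point $z'$, at cost $d(z,z')$.
\item A \emph{diagonal step} adds $(1,1)$. It is available when both unit intervals are one-symbol segments whose symbols may form an arc, and it has the cost of that arc.
\end{itemize}
A \emph{path} is a walk whose coordinates never decrease. For $z\le z'$, let $\opt(z,z')$ be the least cost of a path from $z$ to $z'$. Put $\opt=\opt((0,0),(N_1,N_2))$.

\begin{theorem}[Comparison]\label{thm:query}
In time $\Oh(N_1+N_2+1)$ we can compute a number that w.h.p.\ lies between $D(X[x,x')X[y',y))$ and $(1+O(\eps))a_0\opt$.
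\end{theorem}

\subsection{High level description}

We divide the time axis recursively into $M$ slabs. The natural dynamic program chooses a \emph{route}, namely the points where the path passes from one slab to the next, and adds up $M$ recursive values. We would like to sample these $M$ values. There are far too many routes for that, since some route would overfit the sample. So we work in rounds, and in each round we allow only a short list of routes.

Most of the list is sampled by Clarkson's rule. In all but $M^2$ rounds it contains a route as good as that of the optimal path. In the remaining rounds we rely on a predicted route, which needs to be only moderately accurate. To predict, we use the fact that in most slabs $\Delta$ changes in proportion to the cost paid, which we know approximately from an earlier round. The outline is what makes this relation determine the route.

Preparing a list needs the values of all $M$ slabs, but only from earlier rounds. There are far fewer rounds than levels, so these expensive steps are rare along any chain of recursive calls.

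\subsection{Paths, slabs and entries}

\begin{lemma}\label{lem:paths}
\begin{enumerate}
\item[(a)] Every walk from $(0,0)$ to $(N_1,N_2)$ costs at least $D(X[x,x')X[y',y))$.
\item[(b)] A step of cost $c$ changes $\Delta$ by at most $c$, the offset by at most $Ac$, and the time by at most $Ac+2$.
\item[(c)] For any $u\le u'$, a path from $z$ to $z'$ can be turned into a path from $u$ to $u'$ at extra cost $O(\|z-u\|_1+\|z'-u'\|_1)$.
\item[(d)] If the $i$-th coordinate of a path of cost $c$ starts at or before $s$ and ends at or after $s'\ge s$, then $d_i(s,s')\le\eta_i(s')-\eta_i(s)+O(Mc)+1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Merge consecutive jumps, so that all coordinates visited are real. At the point given by cuts $u$ and $w$, consider $D(X[x,u)X[w,y))$. By Claim~\ref{cl:basic}(a), no step increases this quantity by more than its cost.

(b) This follows from Lemma~\ref{lem:outline}. A free diagonal step raises both $\eta_1$ and $\eta_2$ by $1/2$.

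(c) Clamp the path to the box between $u$ and $u'$, and add a jump at each end. Clamping one side of the box by $g$ turns at most $g$ diagonal steps into unit jumps, and changes the cost of at most one jump by at most $g$. The other steps do not become more expensive.

(d) Take $i=1$; the other case is symmetric. Consider the free diagonal steps whose first coordinates lie within $[s,s']$. By Lemma~\ref{lem:outline}, the coordinate range of any step that is not free has $d_1$-diameter $O(M)$ times its cost. So if there are no such free steps, then $d_1(s,s')$ and $|\eta_1(s')-\eta_1(s)|$ are both $O(Mc)$. Otherwise we may move $s$ and $s'$, by $O(Mc)$ in $d_1$, to the start of the first and the end of the last. The substring between them then consists of $m$ opening symbols, separated by strings of total Dyck edit distance at most $c$. By Claim~\ref{cl:basic}, its Dyck edit distance is at most $m/2+1+c$. Its gain in $\eta_1$ is at least $m/2-c$.
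\end{proof}

\paragraph{Seeds}
We use the following result.

\begin{theorem}[\cite{AKO10}; see \cite{KMS23} for this parametrization]\label{thm:ako}
For every integer $q\ge2$, the edit distance of two strings of length at most $w$ can be approximated within a factor $O(q\log w)$, with probability at least $2/3$, in time $wq^{O(1)}(\log w)^{O(1+\log_qw)}$.
\end{theorem}

Write a string along each outline, with one letter per unit interval. A one-symbol segment that is opening (in the first outline) or closing (in the second) receives its type. Every other unit interval receives a letter that does not occur in the other string. For $z\le z'$, the edit distance of the corresponding substrings lies between $\opt(z,z')/2$ and $A\opt(z,z')$.

Apply Theorem~\ref{thm:ako} with $q=2^{\lceil\log^2\ell\rceil}$, take the median of $\ell^2$ runs, and rescale. W.h.p.\ this gives, for all $z\le z'$, a \emph{seed} $b(z,z')$ that is zero or a power of two and satisfies
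\[
\opt(z,z')\le b(z,z')\le K\opt(z,z').
\]
Here $K=2^{\Theta(\log^2\ell)}$ is a power of two, so it exceeds every fixed power of $\ell$. A seed is computed only when needed, in time $\Oh(\tau(z')-\tau(z)+1)$, and then stored. We assume that all seeds are correct. Let $b_{\max}$ be $2K$ times the seed of $((0,0),(N_1,N_2))$.

\paragraph{Entries}
Let $H=O(\ell/\log\ell)$ be the least nonnegative integer with $M^H\ge N_1+N_2$. The \emph{slabs} are the time intervals $[iM^j,(i+1)M^j]\subseteq[0,M^H]$ with $j\ge0$. They form an $M$-ary tree.

An \emph{entry} is a triple $e=(v,z,z')$, where $v$ is a slab and $z\le z'$ are points with times in $v$ and seed $b=b(z,z')\le b_{\max}$. The root entry is $([0,M^H],(0,0),(N_1,N_2))$.

An entry is \emph{terminal} if $b\le K^3$. This includes all entries with $|v|=1$. The value $W_t(e)$ of a terminal entry, in every round $t$, is the least cost of a path from $z$ to $z'$ when jumps are charged by $\hat d$. By Lemma~\ref{lem:paths}(b), a banded dynamic program finds it in time $|v|K^{O(1)}$.

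Now let $e$ be non-terminal, and put $g=b/K^2$. Then $1\le g\le\opt(z,z')/K$. Let $\tau_0<\dots<\tau_M$ be the boundaries of the sub-slabs $v_1,\dots,v_M$ of $v$. Let $G_j$ consist of the points $u$ such that
\begin{itemize}
\item $z\le u\le z'$, and both coordinates of $u$ are multiples of $g$;
\item the time of $u$ is within $Kb$ of $\tau_j$, and its offset is within $Kb$ of the offset of $z$.
\end{itemize}
As with the windows of~\cite{GRS20}, the spacing is proportional to the distance in question, so $|G_j|=K^{O(1)}$. The \emph{children} of $e$ are the entries $(v_i,u,u')$ with $u\in\{z\}\cup G_{i-1}$ and $u'\in\{z'\}\cup G_i$.

\paragraph{Routes}
Put $G=\{z,z'\}\cup\bigcup_jG_j$. A \emph{route} is any sequence $\pi=(z_0,\dots,z_M)$ in $G$ with $z_0=z$ and $z_M=z'$. There are $K^{O(M)}$ routes. Given values $F$ on the children, the \emph{price} of $\pi$ is
\begin{equation}\label{eq:price}
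F[\pi]=\sum_{i=1}^M\min\Big\{\hat d(z_{i-1},z_i),\ \min_{\text{children }(v_i,u,u')}\big(\hat d(z_{i-1},u)+F(v_i,u,u')+\hat d(u',z_i)\big)\Big\}.
\end{equation}

\subsection{Query phase algorithm}\label{sub:alg}

We first define values $W_t(e)$ for all non-terminal entries. Subsection~\ref{sub:time} shows how to estimate the one that we need without computing the rest. Put $T=\lceil\ell/M\rceil$. There are $T^*=\Theta(T\log K)\le\ell$ rounds. Every route of $e$ has a weight, initially $1$. Round $t$ consists of the following steps.

\subsubsection*{A: The list}
Sample $\ell^3$ routes independently, in proportion to their weights. The list $\mathcal L_t$ consists of these routes and the predictions from Step~D of all earlier rounds.

\subsubsection*{B: The value}
With the numbers $U_{t'}$ from Step~D of the earlier rounds, put
\begin{equation}\label{eq:value}
W_t(e)=\min\Big\{b,\ \min_{t'<t}U_{t'},\ \min_{\pi\in\mathcal L_t}W_t[\pi]\Big\}.
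\end{equation}

\subsubsection*{C: Reweighting}
For every child $e'$, obtain an estimate $E_t(e')$ with
\begin{equation}\label{eq:E}
W_t(e')\le E_t(e')\le(1+1/K)W_t(e')+g .
\end{equation}
These estimates are constructed in Subsection~\ref{sub:time}. They are correct w.h.p.\ and do not depend on the samples drawn at $e$. Double the weight of every route whose price under $E_t$ is smaller than that of all routes sampled in this round.

\subsubsection*{D: Predictions}
Consider prices under $E_t$. For $0<j<M$ and $u\in G$, let $P_j(u)$ be the least sum of the first $j$ terms of~\eqref{eq:price} over routes with $z_j=u$. Let $S_j(u)$ be the least sum of the remaining terms over such routes. Put
\[
U_t=\min_{j,u,u'}\big(P_j(u)+\hat d(u,u')+S_j(u')\big),\qquad
\lambda=\frac{\Delta(z')-\Delta(z)}{U_t},
\]
with $\lambda=0$ if $U_t=0$. The \emph{score} of $u$ at boundary $j$ is
\[
|\Delta(u)-\Delta(z)-\lambda P_j(u)|+|\Delta(z')-\Delta(u)-\lambda S_j(u)| .
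\]
Write $z'-z=(p,q)$. The \emph{wide candidates} at $j$ are the points of $G_j$ whose time is within $2g$ of $\tau_j$. The \emph{narrow candidates} are those wide candidates whose coordinates differ from the coordinates of $z+\frac jM(p,q)$ by at most $p/M^{10}+g$ and $q/M^{10}+g$, respectively.

We predict one route for each kind of candidate. Its point $z_j$ is $z$ if $\tau_j\le\tau(z)$, and $z'$ if $\tau_j\ge\tau(z')$. Otherwise it is a candidate of least score, or $z$ if there is no candidate.

\medskip
We assume from now on that~\eqref{eq:E} always holds. By induction, $W_t(e)$ is at least the cost of some walk from $z$ to $z'$. Also $U_t\le E_t[\pi]$ for every route $\pi$, so
\begin{equation}\label{eq:mono}
W_{t'}(e)\le(1+1/K)W_t(e)+Mg\qquad\text{for all }t'>t.
\end{equation}

\begin{claim}[Reweighting, after \cite{Cla95}]\label{cl:clarkson}
W.h.p., no route of any entry is doubled in more than $M^2$ rounds.
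\end{claim}
\begin{proof}
Fix an entry and a round, and sort the routes by their price under $E_t$. With probability at least $1-e^{-\ell^2}$, the sample hits the shortest prefix that holds at least a $1/\ell$ fraction of the weight. The total weight then grows by a factor at most $1+1/\ell$. W.h.p.\ this holds for all $n^{O(1)}$ entries and rounds. The final total weight is then $K^{O(M)}\le2^{M^2}$.
\end{proof}

\subsection{Approximation}

The analysis uses the parameters
\[
\nu=M^{-3},\qquad \xi=M^{-9},\qquad \gamma=M^{-22},\qquad J=M^{25},\qquad L=M^{2J}.
\]

\paragraph{The comparison tree}
We round an optimal path from the top down. Start with the root entry and an optimal path. Suppose that we have reached an entry $e=(v,z,z')$ with a path of cost $c^0$. If $e$ is terminal or $c^0\ge b$, then $e$ is a leaf.

Otherwise, for each $i$, take the subpath between the first and the last vertex with time in $v_i$, if there are such vertices. Discard it if it advances by less than $2g$ in some coordinate. If it is kept, round its start up and its end down to multiples of $g$, leaving $z$ and $z'$ unchanged, and adjust it by Lemma~\ref{lem:paths}(c). Join $z$, the kept subpaths and $z'$ in order by single jumps, called \emph{connectors}. Continue recursively with the kept subpaths.

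A discarded subpath has fewer than $2g$ diagonal steps, and at most $M$ steps cross a boundary. By the triangle inequality, one level thus adds $O(Mg)=O(Mc^0/K)$ to the cost. Let $c_e$ be the cost of the path of $e$ after all levels have been rounded. Then
\begin{equation}\label{eq:root}
c_{\rm root}\le(1+O(HM/K))\opt ,
\end{equation}
and $b/K\le c_e\le2b$ at every internal node. Each kept subpath has seed at most $Kc_{\rm root}\le b_{\max}$. By Lemma~\ref{lem:paths}(b), its ends lie in $\{z\}\cup G_{i-1}$ and $\{z'\}\cup G_i$. So it is a child of $e$, which we call a \emph{kept child}. Every leaf satisfies $W_t(e)\le a_0c_e$ in all rounds.

The \emph{true route} $\pi^*=(z_0^*,\dots,z_M^*)$ of an internal node is defined as follows. For $0<j<M$, the point $z_j^*$ is the end of the last kept child in $v_1,\dots,v_j$, or $z$ if there is none.

We will use the following quantitative form of Jensen's inequality.

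\begin{claim}\label{cl:jensen}
Let $f$ be convex, $c_i\ge0$, $c=\sum_ic_i>0$ and $r=\sum_i\sigma_i/c$. Define the \emph{gap} as $\sum_ic_if(\sigma_i/c_i)-cf(r)\ge0$, where terms with $c_i=0$ are limits. If $f''\ge\mu$ within distance $\delta$ of $r$, then
\[
\sum_i|\sigma_i-rc_i|\le\delta c+\frac{2\cdot{\rm gap}}{\mu\delta}.
\]
\end{claim}
\begin{proof}
By convexity, $f(r')-f(r)-f'(r)(r'-r)\ge\frac{\mu\delta}2(|r'-r|-\delta)$ for all $r'$. Substitute $r'=\sigma_i/c_i$, multiply by $c_i$, and sum.
\end{proof}

\paragraph{Smooth nodes}
The path of a node $e$ is a concatenation of \emph{parts} of two kinds. The \emph{deep parts} are the paths of the nodes exactly $J$ levels below $e$. The \emph{remnants} are the connectors and leaves met before that level.

Associate five numbers with each node or remnant: its cost $c$, its change $\delta$ in $\Delta$, its advances $p$ and $q$ in the two coordinates, and a width $w$. The width of a node is the length of its slab, and a remnant has width $0$. We add one fictitious part that has the missing width and whose other numbers are $0$. All five numbers of $e$ are then sums over its parts.

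Let $f(r)=\ln\frac{r+L^2}{r+1/L}$. On $r\ge0$ this function is convex, with values in $[0,3\ln L]$. Put $\Lambda=2+9\ln L$ and
\[
\Gamma=\Lambda c-\delta^2/c-cf(p/c)-cf(q/c)-cf(w/c),
\]
with $\Gamma=0$ if $c=0$. Since $|\delta|\le c$, we have $c\le\Gamma\le\Lambda c$. Define $\loss(e)$ as $\Gamma(e)$ minus the sum of $\Gamma$ over the deep parts. It equals the sum of $\Gamma$ over the remnants plus four gaps, one for each of $\delta,p,q,w$.

An internal node $e$ is \emph{smooth} if
\begin{itemize}
\item $\loss(e)\le\gamma c_e$, and
\item the deep parts whose slabs touch one of $\tau_1,\dots,\tau_{M-1}$ cost at most $\gamma c_e$ in total.
\end{itemize}

\begin{lemma}\label{lem:smooth}
In the subtree of any node $e_0$, the internal nodes that are not smooth have total cost $O(\nu\ell c_{e_0})$.
\end{lemma}
\begin{proof}
The losses are nonnegative, and their sum telescopes to at most $J\Lambda c_{e_0}$. So the nodes that violate the first condition have total cost at most $J\Lambda c_{e_0}/\gamma\le M^{73}c_{e_0}\le\nu\ell c_{e_0}$.

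Next, fix a step of the path. Suppose that it lies in a deep part of $e$ that touches an inner boundary of $e$. For each of the next $J-2$ nodes that contain the step, it lies in the first or the last slab two levels further down. That slab touches no inner boundary of the node. So the step is counted in the second condition at most $1+H/(J-1)\le2\ell/J$ times. The nodes that violate this condition have total cost at most $2\ell c_{e_0}/(J\gamma)=2\nu\ell c_{e_0}$.
\end{proof}

The next lemma shows that, at a smooth node, the single number $\Delta(u)$ locates a candidate $u$ in the metric $d$.

\begin{lemma}\label{lem:locate}
Let $e$ be smooth, put $c=c_e$, and let $c_j$ be the cost of its path up to $z_j^*$. For one of the two kinds of candidates, the following hold for all $j$ with $\tau(z)<\tau_j<\tau(z')$.
\begin{enumerate}
\item[(a)] $\Delta(z_j^*)-\Delta(z)=\frac{c_j}{c}(\Delta(z')-\Delta(z))\pm O(\xi c)$.
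\item[(b)] Some candidate $u^*$ has $d(u^*,z_j^*)=O(\xi c)$.
\item[(c)] Any two candidates $u,u'$ satisfy $d(u,u')\le|\Delta(u)-\Delta(u')|+O(\xi c)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The remnants cost at most $\gamma c$, and each of the four gaps is at most $\gamma c$. Claim~\ref{cl:jensen} for the square function, with radius $\sqrt\gamma$, gives (a).

Since $e$ has a kept child, $p,q\ge2g$. The connector that starts at $z_j^*$ spans the time $\tau_j$, so its bounding box contains a point of time $\tau_j$. By Lemma~\ref{lem:outline}, this point is within $O(M\gamma c)$ of $z_j^*$ in $d$. Round its coordinates to neighboring multiples of $g$ between those of $z$ and $z'$. This gives a wide candidate $u^*$ that satisfies (b).

For (c), we will show that in each coordinate there is a subpath of cost $O(c/M^{10})$ whose range contains that coordinate of every candidate, up to an error $g$. This suffices. If $u$ and $u'$ are comparable, then $d(u,u')\le4g$ because their times are close. Otherwise, say that $u'$ has the larger first coordinate and the smaller second one. Adding the two bounds from Lemma~\ref{lem:paths}(d) gives $d(u,u')\le\Delta(u')-\Delta(u)+O(\xi c)$.

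\textbf{Case 1: $|v|\ge M^JK^2b$.} We use wide candidates. All candidates and all vertices of the path have offset within $Kb$ of that of $z$. Take the subpath from the last vertex of time at most $\tau_j-K^2b/2$ to the first vertex of time at least $\tau_j+K^2b/2$. Use $z$ or $z'$ if the respective vertex does not exist. This subpath covers both coordinates of all candidates. By Lemma~\ref{lem:paths}(b), its times are within $K^2b$ of $\tau_j$. So its steps belong to remnants or to deep parts that touch $\tau_j$, and it costs at most $2\gamma c$.

\textbf{Case 2: $|v|<M^JK^2b$.} We use narrow candidates. For each $\sigma\in\{p,q,w\}$, the ratio $r=\sigma/c$ lies in $[1/L,L]$. Within distance $\sqrt\gamma\,r$ of $r$ we have $f''=\Omega(r^{-2})$. Claim~\ref{cl:jensen} gives
\begin{equation}\label{eq:prop}
\sum_{\text{parts }i}\Big|\frac{\sigma_i}{\sigma}-\frac{c^{(i)}}{c}\Big|=O(\sqrt\gamma)=O(M^{-11}),
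\end{equation}
where $\sigma_i$ and $c^{(i)}$ are the numbers of part $i$.

First take $\sigma=w$. Every single part costs $O(c/M^{11})$. The parts before our connector have total width at most $j|v|/M$, and those after it at most $(M-j)|v|/M$. So at both ends of the connector, the fraction of the cost already paid is $j/M\pm O(M^{-11})$. By~\eqref{eq:prop} for $p$ and $q$, the same holds for the fractions of $p$ and $q$. Hence $u^*$ is a narrow candidate.

Now take the range of first coordinates within $p/M^{10}$ of that of $z+\frac jM(p,q)$. By~\eqref{eq:prop}, the parts within this range cost $O(c/M^{10})$. Adding at most two more parts gives a subpath that covers the range. The second coordinate is symmetric.
\end{proof}

\paragraph{One pass}
A \emph{pass} consists of $2T$ consecutive rounds, which we renumber $1,\dots,2T$. Let $a\ge a_0$, and assume that
\begin{equation}\label{eq:hyp}
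W_t(e)\le5ac_e\quad\text{for all nodes $e$, from the first round of the pass onwards.}
\end{equation}
The first $T$ rounds are \emph{early} and have weight $\omega_t=\nu$. The others are \emph{late} and have weight $\omega_t=1$. We measure the excess of a value $V$ over a cost $c$ by
\[
\psi(V,c)=\max(0,V/a-c)^2/c,\qquad\psi(0,0)=0 .
\]
For $V\le6ac$, this is $O(c)$ and its slope in $V$ is $O(1/a)$. Put $\psi_t(e)=\psi(W_t(e),c_e)$, which is zero at leaves. Let $\Sigma_t(e)$ be the sum of $\psi_t$ over the kept children of $e$.

\begin{lemma}\label{lem:node}
The sum $\sum_{t\le2T}\omega_t(\psi_t(e)-\Sigma_t(e))$ is at most $O(c_e)$ for every internal node $e$, and at most $O(\nu c_e)$ if $e$ is smooth.
\end{lemma}
\begin{proof}
We omit $e$ from the notation. Give each kept child its value $W_t$, and each connector $a$ times its cost. Let $V_t\le5ac$ be the sum of these values. By Jensen's inequality and~\eqref{eq:E},
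\begin{equation}\label{eq:V}
\psi(V_t,c)\le\Sigma_t,\qquad W_{t+1}(e)\le U_t\le E_t[\pi^*]\le V_t+O(Mac/K).
\end{equation}
Put $\gain_t=\Sigma_t-\psi(U_t,c)$. Then
\begin{equation}\label{eq:gain}
\gain_t\ge-O(Mc/K),\qquad \psi_t-\Sigma_t\le\psi_t-\psi_{t+1}-\gain_t .
\end{equation}
Errors of $O(Mc/K)$ per round add up to less than $\nu c$. By telescoping, the early rounds contribute at most $O(\nu c)$ and the late rounds at most $\psi_{T+1}+O(\nu c)$. This proves the first bound.

Now let $e$ be smooth. If every early round has $\gain_t>\xi^2c$, then~\eqref{eq:gain} bounds the sum by $O(c)-\nu T\xi^2c<0$. So fix an early round $t_0$ with $\gain_{t_0}\le\xi^2c$, and write $U=U_{t_0}$ and $V=V_{t_0}$. If $U\le(1+\nu)ac$, then $\psi_{T+1}\le\nu^2c$ and we are done. Assume that $U>(1+\nu)ac$.

\emph{The true route has a small score.} Beyond $U$, the slope of $\psi(\cdot,c)$ is at least $2\nu/a$. Also $\psi(V,c)-\psi(U,c)\le\xi^2c$. With~\eqref{eq:V}, this gives $|V-U|\le\xi ac$ and $\Sigma_{t_0}-\psi(V,c)\le2\xi^2c$. Apply Claim~\ref{cl:jensen} to the function $\max(0,r-1)^2$ at $r=V/(ac)\ge1+\nu/2$, with radius $\xi$. It shows that the values of the kept children and connectors equal $U/c$ times their costs, up to a total error $O(\xi ac)$.

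Fix $j$ with $\tau(z)<\tau_j<\tau(z')$, and take the kind of candidate and the point $u^*$ from Lemma~\ref{lem:locate}. Replacing $z_j^*$ by $u^*$ in the true route gives, in round $t_0$,
\[
P_j(u^*)\le\frac{c_j}{c}U+O(\xi ac),\qquad S_j(u^*)\le\frac{c-c_j}{c}U+O(\xi ac).
\]
Since $P_j(u^*)+S_j(u^*)\ge U$, both bounds are equalities up to $O(\xi ac)$. Moreover, $|\lambda|\le c/U<1/((1+\nu)a)$. By Lemma~\ref{lem:locate}(a) and (b), the score of $u^*$ is $O(\xi c)$.

\emph{The prediction is accurate.} The predicted point also has score $O(\xi c)$. Assume that $\lambda\ge0$; otherwise negate $\Delta$ and $\lambda$. Name the predicted point and $u^*$ as $u$ and $u'$, in such a way that $\Delta(u')\ge\Delta(u)$. By the definition of $U$,
\begin{align*}
\Delta(z')-\Delta(z)=\lambda U&\le\lambda P_j(u)+\lambda\hat d(u,u')+\lambda S_j(u')\\
&\le\big(\Delta(u)-\Delta(z)\big)+\frac{d(u,u')}{1+\nu}+\big(\Delta(z')-\Delta(u')\big)+O(\xi c).
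\end{align*}
Thus $|\Delta(u)-\Delta(u')|\le d(u,u')/(1+\nu)+O(\xi c)$. Lemma~\ref{lem:locate}(c) now gives $d(u,u')=O(\xi c/\nu)$.

For the other indices $j$, the predicted point equals $z_j^*$ or is joined to it by a connector, of cost at most $\gamma c$. So every predicted point is within $O(\xi c/\nu)$ of the true one. The prediction belongs to every late list, and therefore
\begin{equation}\label{eq:late}
W_t(e)\le V_t+O(M\xi ac/\nu)\qquad\text{in every late round.}
\end{equation}

\emph{The late rounds.} If $\pi^*$ is not doubled in round $t$, some sampled route $\pi$ has $W_t[\pi]\le E_t[\pi]\le E_t[\pi^*]$. Then $\psi_t-\Sigma_t\le O(Mc/K)$ by~\eqref{eq:V}. By Claim~\ref{cl:clarkson} there are at most $M^2$ other rounds. By~\eqref{eq:late}, they contribute $O(M^3\xi c/\nu)=O(\nu c)$ in total.
\end{proof}

\begin{lemma}[Approximation]\label{lem:approx}
W.h.p., $D(X[x,x')X[y',y))\le W_{T^*}({\rm root})\le(1+O(\eps))a_0\opt$.
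\end{lemma}
\begin{proof}
The lower bound follows from Lemma~\ref{lem:paths}(a).

Consider a pass that satisfies~\eqref{eq:hyp}, and sum Lemma~\ref{lem:node} over the subtree of a node $e$. Each level of the subtree has total cost at most $c_e$. With Lemma~\ref{lem:smooth} we get $\sum_t\omega_t\psi_t(e)=O(\nu\ell c_e)$. So some late round has $\psi_t(e)=O(\nu\ell c_e/T)=O(\eps^2c_e)$, that is, $W_t(e)\le(1+O(\eps))ac_e$. By~\eqref{eq:mono}, a bound of this form holds in all later rounds.

Hence~\eqref{eq:hyp} holds in the next pass with $\max(a_0,a/4)$ in place of $a$. By the seeds, it holds in the first pass with $a=K$. After $O(\log K)$ passes we have completed a pass with $a=a_0$. We choose $T^*$ beyond this point and apply~\eqref{eq:root}.
\end{proof}

\subsection{Complexity}\label{sub:time}

A random variable $Z\ge0$ is a \emph{$\beta$-estimate} of $w\ge0$ if $\mathbb E(Z-w)^2\le\beta w$. Zero is a $\beta$-estimate of every $w\le\beta$. Adding the same nonnegative number to $Z$ and $w$ preserves the property.

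\begin{claim}[Minima]\label{cl:min}
Let $Z_1,\dots,Z_m$ be possibly dependent $\beta$-estimates of $w_1,\dots,w_m$. From $O(1+\log m)$ independent copies of this vector we can compute a $48\beta$-estimate of $w=\min_iw_i$.
\end{claim}
\begin{proof}
Take an odd number $s\ge3+\log_2m$ of copies, and let $Z_i'$ be the coordinatewise medians. If $w=0$, then $\min_iZ'_i=0$ surely. Otherwise put $\rho=\max_i|Z_i'-w_i|/\sqrt{\beta w_i}$. Chebyshev's inequality and a union bound give $\Pr[\rho>r]\le m(2/r)^s\le(4/r)^s$ for $r\ge4$. So $\mathbb E\rho^2\le48$.

Clearly $\min_iZ_i'\le w+\rho\sqrt{\beta w}$. For every $i$ we also have $Z_i'\ge(w/w_i)Z_i'\ge w-\rho\sqrt{\beta w}$. We return $\min_iZ_i'$.
\end{proof}

\begin{claim}[Sums]\label{cl:sum}
For $i\le M$ and $0\le j\le m=\lceil\log_2M\rceil$, let $Z_{i,j}$ and $Z'_{i,j}$ be identically distributed $2^{-j}\beta$-estimates of $w_i$. Let $\chi_{i,j}$ be a coin that equals $1$ with probability $2^{-j}$, and $0$ otherwise. If all these variables are independent, then the positive part of
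\[
\sum_{i=1}^M\Big(Z_{i,0}+\sum_{j=1}^m2^j\chi_{i,j}\,(Z_{i,j}-Z'_{i,j-1})\Big)
\]
is a $(6m+2)\beta$-estimate of $w=\sum_iw_i$.
\end{claim}
\begin{proof}
The expectation telescopes to $\sum_i\mathbb EZ_{i,m}$. So the bias is at most $\sum_i\sqrt{\beta w_i/M}\le\sqrt{\beta w}$. Each term of the inner sum has second moment at most $6\beta w_i$. So the variance is at most $(6m+1)\beta w$.
\end{proof}

\paragraph{Evaluation algorithm}
The procedure $\Eval(v,t,\beta)$ receives a batch of entries of the slab $v$. It returns a $\beta$-estimate of $W_t(e)$ for each of them.
\begin{enumerate}
\item Compute the values of the terminal entries. Return $0$ for the other entries with $b\le\beta$. List the children of the remaining entries.
\item For the remaining entries, replay the rounds $t'<t$, omitting Step~B, and then Step~A of round $t$. The samples use random bits stored with the entry and the round.

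To obtain $E_{t'}$, group the entries by their seed $b$. For each $i$, call $\Eval(v_i,t',b/(16K^3))$ independently $\ell^2$ times on all children of the group in $v_i$. These calls use random bits stored with $(v,b,t')$. If $Z$ is the median answer for $e'$, put $E_{t'}(e')=(1+\frac1{2K})(Z+g/4)$.
\item Estimate~\eqref{eq:value}. Use Claim~\ref{cl:min} for the minimum over the list, Claim~\ref{cl:sum} for the sum in~\eqref{eq:price}, and Claim~\ref{cl:min} for the inner minima. The children are estimated by calls $\Eval(v_i,t,\cdot)$. All entries and routes share the same coins and the same calls. We skip every call whose coin is $0$.
\end{enumerate}
Stored bits are generated on first use. For the number of copies in Claim~\ref{cl:min} we always use the same bound $m=K^{O(1)}$. The answer for an entry then depends on the random bits but not on the rest of the batch. By induction on the slabs, this defines $W_t$ and $E_t$ consistently for all entries, whether or not they are requested.

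The coins of Step~3 are independent of the stored bits that define the values being estimated. So the answers are $\beta$-estimates. In Step~2, with $W=W_{t'}(e')$, the median satisfies w.h.p.
\[
|Z-W|\le2\sqrt{Wg/(16K)}\le W/(4K)+g/4 .
\]
This implies~\eqref{eq:E}, simultaneously for all entries. Given the seeds, $E_{t'}$ depends only on the bits of $(v,b,t')$ and of smaller slabs, as Step~C requires.

The algorithm outputs the value of the root if the root is terminal. Otherwise it outputs the estimate of $W_{T^*}({\rm root})$ that is formed as in Step~2 from the root's own seed.

\begin{lemma}[Time complexity]\label{lem:time}
Given correct seeds, the expected running time is $\Oh(N_1+N_2+1)$.
\end{lemma}
\begin{proof}
Assign a number $\bar\beta$ to each call. At the root, $\bar\beta=\beta$. A call from Step~3 multiplies $\bar\beta$ by the same factor as $\beta$, and a call from Step~2 divides $\bar\beta$ by $16K^3$. Then $\bar\beta$ is at most the parameter $\beta$ of the call and of all its ancestors.

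\emph{Batch size.} We claim that a batch has at most $K^{O(1)}b_{\max}/\bar\beta$ distinct entries. Every offset that occurs is $O(HKb_{\max})$ in absolute value. Every endpoint, other than the two of the root, belongs to a set $G_j$ of an entry in an ancestor call, with some seed $b>\bar\beta$. Fix that call, $b$ and $j$. The point then lies on the grid of spacing $b/K^2$, and its time is within $Kb$ of a fixed value. There are $K^{O(1)}b_{\max}/b$ such points. So there are $K^{O(1)}b_{\max}/\bar\beta$ possible endpoints in all.

For a pair of endpoints other than the root's, consider the ancestor call in which the pair was first formed. One endpoint belongs to some $G_j$, and by Lemma~\ref{lem:paths}(b) its offset is within $2Kb$ of the offset of the other. Given the other endpoint, the call, $b$ and $j$, it has $K^{O(1)}$ possible values. This proves the claim.

\emph{Work.} Define the \emph{load} of a call as $|v|b_{\max}/\bar\beta$. Apart from recursion, an entry takes time $\Oh(|v|)$. This covers the seeds of its children and the enumeration of its $K^{O(M)}$ routes; all numbers have $\ell^{O(1)}$ bits. So the work in a call is $\Oh({\rm load})$.

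The calls from Step~2 have total load $K^{O(1)}$ times that of their parent. Step~3 makes $(\log\ell)^{O(1)}$ potential calls for each $v_i$. Each is made with probability $2^{-j}$ for some $j$, and has parameter at least $2^{-j}\beta/(\log\ell)^{O(1)}$. Their expected total load is thus $(\log\ell)^{O(1)}$ times that of the parent.

A chain of calls has length at most $H$. At most $T^*$ of its calls come from Step~2, because each of these decreases $t$. The coins along one chain are distinct, and hence independent. A root call has load $K^{O(1)}M^H$. The expected total load is therefore at most
\[
K^{O(1)}M^H\cdot(H+1)2^H\cdot(\log\ell)^{O(H)}\cdot K^{O(T^*)} .
\]
Since $H=O(\ell/\log\ell)$ and $K^{O(T^*)}=2^{O(\ell\log^4\ell/M)}$, this is $\Oh(N_1+N_2+1)$.
\end{proof}

\subsubsection*{Completing the proof of Theorem~\ref{thm:query}}
By~\eqref{eq:E} and Lemma~\ref{lem:approx}, the output is correct w.h.p. Abort a run that exceeds ten times the bound of Lemma~\ref{lem:time}, and return the median of $\ell^2$ independent runs. \qed

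\section{Dyck Edit Distance: $(1+o(1))$-approx in $n^{1+o(1)}$ Time}

In this section we combine preprocessing and comparison to prove Theorem~\ref{thm:main}. Put $r=\lceil\sqrt M\rceil$ and $B=\lceil n^{1/r}\rceil$. We solve strings of length at most $B$ exactly. For a string $X$ of length at most $B^i$, where $2\le i\le r$, we proceed as follows.

\subsubsection*{Step A: Preprocessing the windows}
Partition $X$ into at most $B$ windows of length at most $B^{i-1}$. Apply Theorem~\ref{thm:pre} once to each window, with the recursive algorithm as the subroutine. No other step is recursive. We repeat the next two steps for every power of two $k\le2|X|$ and return the smallest answer.

\subsubsection*{Step B: Choosing portals}
The \emph{critical heights} are the heights at the ends of the windows and the minimum heights of the windows. For each window and each critical height $h_0$, mark the first and the last cut of the window with height at most $h_0+12k$, if they exist. A marked cut lies inside no hill of its window, so it is exposed.

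Divide each outline into cells of $\lceil\eps k/B\rceil$ consecutive integers. In each cell that comes within $38Ak$ of a marked cut, select the first real integer, if there is one. The selected cuts and the ends of the windows are the \emph{portals}. There are $(B\ell)^{O(1)}$ of them.

\subsubsection*{Step C: Dynamic programming}
For portals $x\le y$, in order of increasing $y-x$, let $F(x,y)$ be the minimum of the following.
\begin{itemize}
\item The oracle value $\hat d(x,y)$, if $x$ and $y$ belong to one window.
\item $F(x,u)+F(u,y)$, for a portal $x<u<y$.
\item $F(x',y')$ plus the output of Theorem~\ref{thm:query} for $X[x,x')$ and $X[y',y)$. Here $x\le x'$ are portals of one window, $y'\le y$ are portals of a later window, and $(x',y')\ne(x,y)$.
\end{itemize}
The answer is $F(0,|X|)$.

\begin{lemma}[Approximation]\label{lem:outer}
If the recursive calls approximate within $\alpha\le2$, then w.h.p.\ the algorithm approximates $D(X)$ within $(1+O(\eps))\alpha$.
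\end{lemma}
\begin{proof}
Claim~\ref{cl:basic}(a) and induction give $F(x,y)\ge D(X[x,y))$. For the upper bound, take $k$ with $D(X)\le k<2D(X)$. Take the matching from Theorem~\ref{thm:exposed}(a), whose cost is $c\le(1+2\eps)D(X)\le2k$.

\emph{Stems.} The long arcs between two given windows are nested, and we call them a \emph{stem}. There are $O(B)$ stems, since they form an outerplanar graph on the windows. The ends of the arcs of a stem span two intervals $[x,x')$ and $[y',y)$, which contain no ends of other long arcs. We call $x,x',y',y$ the \emph{corners} of the stem. The rest of the string consists of $O(B)$ possibly empty \emph{gaps}. Each gap lies in one window and is matched by itself.

Both cuts next to an end of a long arc are visible, and hence exposed. So each stem gives a path in the sense of Section~\ref{sec:query}, with a diagonal step for each arc and jumps between them. The costs of these paths and the Dyck edit distances of the gaps add up to at most $c$.

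\emph{Corners have nearly critical heights.} Let $\delta(u)$ be the number of arcs that cover a cut $u$, and $\delta_L(u)$ the number of long ones. Then $|h-\delta|\le3c$. Within a window, $\delta_L$ first falls and then rises. Its minimum is attained at a visible cut, so it is also the minimum of $\delta$ in that window. We claim that the value of $\delta_L$ at a corner is its value at the end of some window or its minimum in some window.

Suppose that $\delta_L(x)=\delta_L(y)$ is the minimum in neither of the stem's two windows. Then the long arc directly above the stem has its ends in these two windows. It would belong to the stem, a contradiction.

Suppose that $\delta_L(x')=\delta_L(y')$ is not the value at the right end of the left window. Then another long arc starts in that window after $x'$. The first such arc ends in a window strictly between the two. That window lies entirely under the stem, and its minimum is $\delta_L(x')$, attained just after the end of this arc. This proves the claim. Hence every corner has height within $6c\le12k$ of a critical height $h_0$.

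\emph{Corners are close to portals.} Let $u$ be a corner in the left window of its stem; the other case is symmetric. Let $u_0\ge u$ be the last cut of this window with height at most $h_0+12k$. Since $u$ is visible, every arc with exactly one end in $[u,u_0)$ leaves to the right. The number of these arcs is $\delta(u_0)-\delta(u)\le24k+6c\le36k$. Therefore $D(X[u,u_0))\le38k$. By Lemma~\ref{lem:outline}, $u$ is within $38Ak$ of the marked cut $u_0$ in the outline.

Move each corner to the first real integer of its cell, which is a portal. This preserves the order of the corners and moves each by at most $\eps k/B$. By Lemmas~\ref{lem:outline} and~\ref{lem:paths}(c), the total cost of the stems and gaps rises by $O(\eps k)$. The stems do not cross, so the dynamic program considers this decomposition. It estimates each stem and each gap within a factor $(1+O(\eps))\alpha$.
\end{proof}

\subsubsection*{Completing the proof of Theorem~\ref{thm:main}}

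\paragraph{Approximation:}
By Lemma~\ref{lem:outer} and induction, the factor on strings of length at most $B^i$ is $(1+O(\eps))^i$. For $i\le r$ this is $1+O(M^{-1/2})=1+(\log n)^{-\Omega(1)}$, and in particular at most $2$. There are $n^{O(1)}$ comparisons in total, so w.h.p.\ all of them succeed.

\paragraph{Complexity:}
Apart from recursion, a string of length $m\ge1$ takes time $(B\ell)^{O(1)}\Oh(m)$. This is $\Oh(m)$, because $B=2^{O(\ell/\sqrt M)}$. Each window is preprocessed only once, so by Theorem~\ref{thm:pre} the recursive calls have total length $m\ell^{O(1)}$. The strings on all $r$ levels thus have total length $n\ell^{O(r)}=\Oh(n)$. The running time is $\Oh(n)=n^{1+O(\log\log\log n/\log\log n)}$. \qed

\end{document}
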